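# Arnold Diffusion Along Homoclinic Tubes in the Nonlinear Schrödinger Equation Under Hamiltonian Perturbations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the focusing cubic nonlinear Schrödinger equation on the circle under autonomous perturbations $\varepsilon g(|q|^2)q$, where $g$ is smooth and vanishes near the intensity of an unstable plane wave. First, isospectral theory is used to foliate the center manifold of the plane wave by infinite dimensional tori. Then a Melnikov calculation gives a transversal homoclinic tube, with estimates uniform in the mode number. Finally, for an open dense set of $g$ and all small $\varepsilon\ne0$, we prove Arnold diffusion in all of the infinitely many actions. In a region independent of $\varepsilon$, arbitrary neighborhoods of any two tori of equal energy are joined by an orbit. Moreover, a single smooth solution accumulates on all smooth tori of its energy in this region. That solution is unbounded in $H^s$ for every $s>1$.

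## 1. Introduction

A homoclinic tube, a notion due to Silnikov [22], is a transversal intersection of the unstable and stable manifolds of a normally hyperbolic invariant manifold. Li found such tubes for Hamiltonian perturbations of the cubic nonlinear Schrödinger equation (NLS) [17] and of its integrable discretization [18]. His aim was to understand the dynamics that they create in the partial differential equation. In [19] he proved Arnold diffusion for a five dimensional discretization and discussed the infinite dimensional case as an open problem.

That problem is difficult for three reasons.

1. One needs invariant tori and an inclination lemma in infinite dimensions.
2. There are infinitely many Melnikov integrals, and they tend to zero as the mode number grows, while $\varepsilon$ stays fixed.
3. Each passage through the tube disturbs all modes, and the disturbance of the low modes far exceeds the displacement sought in a high one.

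Here we prove Arnold diffusion for the partial differential equation. The perturbation is local, autonomous, and invariant under translations and phase rotations. As in Arnold's example [2], it vanishes on the invariant tori. In a fixed region of the center manifold, mass and energy turn out to be the only obstructions to diffusion (Theorem 2.1).

To overcome the second difficulty we use the four-wave harmonic $z_m\bar z_{m-1}^2z_{m-2}$ of the Melnikov potential. Its coefficient stays away from zero as $m\to\infty$. To overcome the third we use time reversal to undo a passage. Passing through the tube, rotating one angle and passing back defines a vector field. Averaging this field over the tori isolates one harmonic exactly.

Arnold diffusion is known for infinite lattices [14, 9], and chaotic exchanges of energy are known for some Hamiltonian PDEs over long finite times [10]. We know of no published proof of Arnold diffusion for small local perturbations of the one dimensional cubic NLS. Our result also bears on Bourgain's question about unbounded Sobolev norms [3]. On the two-torus, large finite growth was proved in [6], and near finite-gap tori in [12]. Unbounded orbits were obtained for modified nonlinearities in [13], and recently announced for the cubic equation in [5]. Our unbounded orbits occur arbitrarily close to an integrable equation, whose smooth solutions are bounded in every $H^s$.

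Several tools are borrowed. Building a normal form from a torus action follows Zung [24]; see [16] for infinite dimensional elliptic points and [15] for the linearization at unstable plane waves. The scattering map is due to Delshams, de la Llave and Seara [7]. Combining it with recurrence of the inner dynamics follows [8], and studying closed sets invariant under several maps goes back to [21].

Section 2 states the results. Section 3 develops the isospectral theory, and Section 4 constructs the coordinates. Section 5 contains the Melnikov analysis, Section 6 proves the diffusion, and Section 7 concludes.

## 2. Formulation of the Problem

Consider
$$iq_t+q_{xx}+2|q|^2q=\varepsilon g(|q|^2)q,\qquad q(t,x+2\pi)=q(t,x)=q(t,-x).\tag{2.1}$$
Fix $1/4<\rho_-<7$ and $\rho_+>\rho_-$. Let $\mathcal G$ be the Fréchet space of real $C^\infty$ functions supported in $[\rho_-,\rho_+]$. Let $\mathcal G_\omega$ consist of those that are real analytic and not identically zero on some interval $(\rho_-,\rho_-+\kappa)$. An example is
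$$g(\rho)=\exp\Big(-\frac1{(\rho-\rho_-)(\rho_+-\rho)}\Big),\qquad \rho_-<\rho<\rho_+ .$$
The set $\mathcal G_\omega$ is dense: cut off any element of $\mathcal G$ near $\rho_-$ and add a small multiple of this example.

Write $\langle\cdot\rangle$ for the mean in $x$, and let $G'=g$, $G(0)=0$. Then (2.1) reads $iq_t=\partial H/\partial\bar q$, where
$$H=H_0+\varepsilon H_1,\qquad H_0=\langle|q_x|^2-|q|^4\rangle,\qquad H_1=\langle G(|q|^2)\rangle .$$
The mass $\langle|q|^2\rangle$ and the energy $H$ bound the $H^1$ norm. Hence there is a global flow $F^t_\varepsilon$, smooth in the datum and in $\varepsilon$ on every $H^\sigma$. Throughout, $\sigma\ge1$ is an integer. The phase space is
$$\mathcal S^\sigma=\{q\in H^\sigma \text{ even}:\ \langle|q|^2\rangle=a^2\}/(q\sim e^{i\gamma}q),\qquad \mathcal S^\infty=\bigcap_\sigma\mathcal S^\sigma .$$

Suppose that $1/2<a<1$ and $a^2<\rho_-$. The plane wave $q_c=ae^{2ia^2t}$ is then a fixed point in $\mathcal S^\sigma$, with eigenvalues $\pm\mu$ and $\pm i\omega_k$, where
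$$\mu=\sqrt{4a^2-1},\qquad \omega_k=k\sqrt{k^2-4a^2}\quad(k\ge2).$$
In Section 4 we construct its local center manifold $W^c$, of codimension 2, with complex coordinates $z=(z_k)_{k\ge2}$. It is foliated by invariant tori, on which the actions $I_k=|z_k|^2$ are constant. These objects do not depend on $\varepsilon$.

**Theorem 2.1.** *There is an open dense set $\mathcal G_*\subset\mathcal G$, containing $\mathcal G_\omega$, with the following property. For each $g\in\mathcal G_*$ there are an amplitude $a$ as above, numbers $r,\varepsilon_0>0$ and an open interval $\mathcal E$ such that*
$$\mathcal D=\Big\{z\in W^c:\ \sum_{k\ge3}k^2I_k<r^2,\ \ H(z)\in\mathcal E\Big\}$$
*contains exactly one torus for each energy in $\mathcal E$ and each sequence $(I_k)_{k\ge3}$ obeying the inequality. For every $0<|\varepsilon|<\varepsilon_0$:*

1. *If two smooth points of $\mathcal D$ have equal energy, and $U,U'$ are any neighborhoods of them in $\mathcal S^\infty$, then $F^t_\varepsilon(U)\cap U'\neq\emptyset$ for some $t>0$.*
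2. *Every $\mathcal S^\infty$-neighborhood of a smooth point of $\mathcal D$ contains a datum, with energy $E\in\mathcal E$, whose $\omega$-limit set in $\mathcal S^\infty$ contains all smooth points of $\mathcal D$ of energy $E$.*

**Corollary 2.2.** *The solutions in part 2 satisfy*
$$\liminf_{t\to\infty}\|q(t)\|_{H^s}<\infty,\qquad \limsup_{t\to\infty}\|q(t)\|_{H^s}=\infty\qquad\text{for every }s>1 .$$

## 3. Isospectral Theory for the NLS Equation

### 3.1 A Sequence of Invariants

Here we drop evenness and replace $(q,\bar q)$ by an arbitrary pair $(q,\tilde q)\in L^2\times L^2$. The Lax pair for $\varepsilon=0$ is
$$\psi_x=\begin{pmatrix}-i\lambda&q\\-\tilde q&i\lambda\end{pmatrix}\psi,\qquad
\psi_t=\begin{pmatrix}-2i\lambda^2+iq\tilde q&2\lambda q+iq_x\\-2\lambda\tilde q+i\tilde q_x&2i\lambda^2-iq\tilde q\end{pmatrix}\psi .\tag{3.1}$$
Let $\Delta(\lambda)$ be the trace of the monodromy matrix of the first equation. We use three facts from [11], rescaled to period $2\pi$.

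- **(G1)** $\Delta$ is entire in $(\lambda,q,\tilde q)$. It is bounded when $\operatorname{Im}\lambda$ and the $L^2$ norms are bounded. The functions $\Delta(\lambda)$ Poisson commute, and they are invariant under the NLS flow, translations and phase rotations.
- **(G2)** For large $|n|$, the two zeros $\lambda_n^\pm$ of $\Delta^2-4$ near $n/2$ satisfy $\sum_n|\lambda_n^\pm-n/2|^2\le C$, locally uniformly in $(q,\tilde q)$.
- **(G3)** Near the zero potential, let $\Gamma_n$ be a small circle about $n/2$ and put
$$\mathcal I_n=\frac1{2\pi^2}\oint_{\Gamma_n}\frac{\lambda\,\Delta'(\lambda)}{\sqrt{\Delta^2-4}}\,d\lambda .\tag{3.2}$$
These are the actions of analytic Birkhoff coordinates. In particular, their Hamiltonian flows are $2\pi$-periodic. For a suitable sign of the root, the quadratic part of $\mathcal I_n$ is $\hat q_{-n}\hat{\tilde q}_n$.

Let $1/2<a<1$. The point $(a,a)$ is critical for $H_0+2a^2\langle q\tilde q\rangle$. Let $\mathcal H_n$, $n\ge1$, be the part of the quadratic term there that involves the modes $\pm n$. Its eigenvalues are $\pm i\omega_n$, where $\omega_1=i\mu$.

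We will use three involutions: the reflection $x\mapsto-x$, the exchange $q\leftrightarrow\tilde q$, and the real structure $(q,\tilde q)\mapsto(\overline{\tilde q},\bar q)$.

**Lemma 3.1.** *On a complex $L^2$-ball about $(a,a)$ there are commuting analytic functions $J_n$, $n\ge1$, determined by $\Delta$, such that:*

1. *$J_n$ and $dJ_n$ vanish at $(a,a)$, and the flow of $J_n$ is $2\pi$-periodic;*
2. *$\sum_n|J_n|$ is bounded;*
3. *the quadratic part of $J_n$ is $\mathcal H_n/\omega_n$, and $J_n$ transforms under the three involutions as this quadratic part does.*

**Proof:** For constant potentials, $\Delta=2\cos 2\pi\sqrt{\lambda^2+q\tilde q}$. Join $0$ to $a$ by a path whose interior lies in the upper half plane, and let $q=\tilde q=c$ move along it. For $n\neq0$, the root $\lambda_n$ of $\lambda^2+c^2=n^2/4$ that starts at $n/2$ remains a zero of $\Delta^2-4$ of multiplicity exactly two. Letting $\Gamma_n$ follow it continues $\mathcal I_n$ analytically along the path.

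On constant potentials the integrand in (3.2) is analytic inside $\Gamma_n$, so $\mathcal I_n=0$. By translation invariance the gradient of $\mathcal I_n$ at such a potential is constant in $x$, and hence zero. Thus the time $2\pi$ map of $\mathcal I_n$ is defined and analytic near the whole path. It is the identity near $0$ by (G3), and therefore along the path. Put $J_n=\pm(\mathcal I_n+\mathcal I_{-n})$. This gives (1).

For (2), take the circles $\Gamma_n$ at the endpoint to have one small radius. By (G1) and Rouché's theorem, on a ball independent of $n$ the two zeros $\lambda_n^\pm$ stay within one third of this radius from the center. Moreover
$$\Delta^2-4=(\lambda-\lambda_n^+)(\lambda-\lambda_n^-)\chi_n^2,$$
with $\chi_n^{\pm1}$ analytic inside $\Gamma_n$ and uniformly bounded on it. Let $\lambda_n^0$ be the midpoint of the two zeros and $\gamma_n$ their difference. The period $\oint\Delta'(\Delta^2-4)^{-1/2}d\lambda$ lies in $2\pi i\mathbb Z$, and vanishes by continuity. Hence
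$$2\pi^2\mathcal I_n=\oint_{\Gamma_n}\frac{\Delta'}{\chi_n}\Big(1-\frac{\gamma_n^2}{4(\lambda-\lambda_n^0)^2}\Big)^{-1/2}d\lambda=O(|\gamma_n|^2),$$
and (G2) gives (2).

For (3), the linearized vector field of $\mathcal I_n+\mathcal I_{-n}$ along the path preserves each plane $e^{ikx}\mathbb C^2$. By periodicity it is diagonalizable with eigenvalues in $i\mathbb Z$, and these cannot vary along the path. By (G3), it vanishes for $k\ne\pm n$ and has eigenvalues $\pm i$ for $k=\pm n$. At the endpoint it commutes with the vector field of $\mathcal H_n$. Commuting traceless invertible $2\times2$ matrices are proportional, and the block $k=n$ determines the block $k=-n$. So the quadratic part is $\pm\mathcal H_n/\omega_n$, which fixes the sign of $J_n$.

The same eigenvalue argument shows that $\mathcal I_n$ and $\mathcal I_{-n}$ have linearly independent quadratic parts. The involutions send $\Delta(\lambda)$ to $\Delta(-\lambda)$ or $\overline{\Delta(\bar\lambda)}$. They therefore permute $\mathcal I_{\pm n}$ up to signs, with conjugated values in the antilinear case. The signs can be read from the quadratic parts. $\Box$

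### 3.2 The Darboux Transformation and the Homoclinic Orbit

Define $\vartheta\in(0,\pi/2)$ by $2a\cos\vartheta=1$. The Darboux transformation of $q_c$ at $\lambda=i\mu/2$ gives the homoclinic solution [1, 20]
$$Q=q_c\,\frac{\cosh(\mu t+2i\vartheta)+\sin\vartheta\cos x}{\cosh\mu t-\sin\vartheta\cos x}.$$
More precisely, let $\Sigma(t,x)$ be the traceless Hermitian matrix with
$$\Sigma_{11}=\frac{\cos\vartheta\sin x}{\cosh\mu t-\sin\vartheta\cos x},\qquad \Sigma_{12}=\frac{Q-q_c}{\mu}.$$
Then $\psi\mapsto(\lambda-i\mu\Sigma/2)\psi$ maps solutions of (3.1) at $q_c$ to solutions at $Q$. We have $Q(-t)=\overline{Q(t)}$ and
$$\frac{|Q|^2}{a^2}=1+\frac{4\sin\vartheta\cos^2\vartheta\,(\cosh\mu t\cos x-\sin\vartheta)}{(\cosh\mu t-\sin\vartheta\cos x)^2}.$$
Thus $|Q|^2$ attains its maximum only at $(0,0)$. This maximum is nondegenerate and equals $P(a)=(a+\mu)^2$.

The function $P$ increases from $1/4$ to $(1+\sqrt3)^2>7$ on $(1/2,1)$. Define $a_0$ by $P(a_0)=\rho_-$, so that $a_0^2<\rho_-$. From now on $a$ lies in a small interval about $a_0$. The constants in Section 4 are uniform on this interval.

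## 4. Coordinate-Expressions for Invariant Submanifolds

### 4.1 A Normal Form at the Plane Wave

Near the plane wave write $q=\sqrt{a^2-\langle|v|^2\rangle}+v$, with $\langle v\rangle=0$. This is a canonical chart on the mass level modulo phase rotations. We complexify it as in Section 3 and regard the $J_n$ as functions of $v$.

**Proposition 4.1.** *There is an analytic canonical transformation $v=\Psi(w)$ on a complex $L^2$-ball, tangent to the identity at $0$, such that $J_n\circ\Psi=\mathcal H_n/\omega_n$ for all $n$. It commutes with translations and with the three involutions, and it depends analytically on $a$.*

**Proof:** By Lemma 3.1 and Cauchy's estimates, the vector fields of $\sum\theta_nJ_n$, $|\theta_n|\le4\pi$, are uniformly Lipschitz on a ball and vanish at $0$. Their time one maps $\phi_\theta$ are thus defined on a fixed smaller ball.

The series $\sum\pm\nabla J_n(v)$ have uniformly bounded partial sums. In a Hilbert space this implies unconditional convergence, so $\phi_\theta(v)$ is continuous in $\theta$ for the product topology. Hence $\phi_\theta$ is a local action of the compact group $\mathbb T^{\mathbb N}$. With Haar measure, put
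$$\Psi_1(v)=\int d\phi_\theta(0)^{-1}\phi_\theta(v)\,d\theta .$$
This map is analytic and tangent to the identity, and it conjugates $\phi_\theta$ to $d\phi_\theta(0)$. It commutes with translations. It also commutes with the involutions, since conjugating $\phi_\theta$ by one of them only changes the signs of some $\theta_n$.

The image of the symplectic form under $\Psi_1$ is invariant under the linear action and agrees with the original form at $0$. Moser's path method with the radial primitive [23] gives an analytic map $\Psi_2$, tangent to the identity, that restores the original form. By construction it commutes with the linear action and with all the symmetries above.

Let $\Psi=(\Psi_2\Psi_1)^{-1}$. Then $J_n\circ\Psi$ and $\mathcal H_n/\omega_n$ generate the same flow and vanish at $0$, so they are equal. Every step is analytic in $a$. $\Box$

Let $|\cdot|_W$ be the sum of the absolute values of the Fourier coefficients. Then $|\cdot|_W\le C\|\cdot\|_{H^1}$, while all modes $e^{ikx}$ have norm one. Call a smooth map between open sets of $H^1$ spaces *regular* if each of its derivatives is a bounded multilinear map for $|\cdot|_W$, uniformly on the domain. Finite dimensional variables and values are allowed. Regularity is preserved by composition. It is also preserved by solving a scalar equation whose derivative in the unknown is bounded away from zero.

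**Lemma 4.2.** *On a fixed $L^2$-ball, $\Psi$ and $\Psi^{-1}$ preserve $H^\sigma$ and are analytic in $H^\sigma$, for every $\sigma$. They are regular on small $H^1$-balls. The map $(\varepsilon,q)\mapsto F^t_\varepsilon q$ is regular on bounded sets, uniformly for bounded $t$.*

**Proof:** Differentiate the identity $\Psi(w(\cdot+y))=\Psi(w)(\cdot+y)$ in $y$, $\sigma$ times. This expresses $\partial_x^\sigma\Psi(w)$ through the $L^2$-derivatives of $\Psi$ and the functions $\partial_x^jw$, $j\le\sigma$, which proves the first assertion.

Next let $f_j\in e^{in_jx}\mathbb C^2$ be unit vectors, and let $f=d^l\Psi(w)[f_1,\dots,f_l]$ and $n=\sum n_j$. The same identity gives
$$(\partial_x-in)f=d^{l+1}\Psi(w)[w_x,f_1,\dots,f_l].$$
Hence $|f|_W\le C\|e^{-inx}f\|_{H^1}\le C_l$, and multilinearity gives regularity. The same argument applies to $\Psi^{-1}$.

Finally, the derivatives of the flow solve linear Schrödinger equations whose coefficients are bounded in $H^1$. Their sources are multilinear in lower derivatives. Since $|\cdot|_W$ is an algebra norm preserved by $e^{it\partial_x^2}$, Gronwall's inequality and induction give the bounds. $\Box$

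### 4.2 Invariant Manifolds and Tori

We return to the even phase space and write $w=\sqrt2\sum_{k\ge1}(\alpha_k+i\beta_k)\cos kx$. Put
$$\xi=\frac{\mu\alpha_1+\beta_1}{\sqrt\mu},\qquad \eta=\frac{\mu\alpha_1-\beta_1}{\sqrt\mu},\qquad z_k=\frac{\sqrt{\omega_k}}k\alpha_k+\frac{ik}{\sqrt{\omega_k}}\beta_k\quad(k\ge2).$$
Then $J_1=i\xi\eta$ and $J_k=I_k=|z_k|^2$. Hamilton's equations for a function $f$ are
$$\dot\xi=-f_\eta,\qquad \dot\eta=f_\xi,\qquad \dot z_k=-if_{\bar z_k}.$$
Complex conjugation of $q$ becomes $(\xi,\eta,z)\mapsto(\eta,\xi,\bar z)$. We write $\|z\|_\sigma^2=\sum k^{2\sigma}|z_k|^2$ and $R_\theta z=(e^{i\theta_k}z_k)$. The flow of $f$ changes $I_k$ at the rate $\partial_{\theta_k}f$.

The function $H_0$ is analytic on an $H^1$-ball and commutes with all $J_n$. So it depends only on $\xi\eta$ and the $I_k$, and its flow is
$$\dot\xi=\tilde\mu\xi,\qquad\dot\eta=-\tilde\mu\eta,\qquad\dot z_k=-i\tilde\omega_kz_k .\tag{4.1}$$
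Here $\tilde\mu$ and $\tilde\omega_k$ are analytic, depend only on $\xi\eta$ and the actions, and equal $\mu$ and $\omega_k$ at the origin.

As $t\to-\infty$, $Q(t)$ tends to the origin along the $\xi$-axis. It lies on the positive half, because $|Q(t,0)|>a$. Fix a large $T$ and write $Q(-T)=(\delta,0,0)$, so that $Q(T)=(0,\delta,0)$. We take $T$ so large that on
$$\mathcal B=\{|\xi|<2\delta,\ |\eta|<2\delta,\ \|z\|_1<\delta\}$$
we have $\sup_x|q|^2<\rho_-$, and $\tilde\mu,\tilde\omega_2$ are bounded below by a positive constant. Then (4.1) is also the perturbed flow in $\mathcal B$, and
$$W^{cu}=\{\eta=0\},\qquad W^{cs}=\{\xi=0\},\qquad W^c=\{\xi=\eta=0\}.$$
We write $h(z)=H_0(0,0,z)$. Since $\Delta$ is conserved, $F_0^{2T}$ preserves $\xi\eta$ and all $I_k$ near $(\delta,0,0)$.

### 4.3 Linearization Along the Homoclinic Orbit

Let $\varrho(t,x;\tau,z)=|q(t,x)|^2$, where $q$ is the unperturbed solution with coordinates $(\delta e^\tau,0,z)$ at time $-T$. Thus $\varrho=|Q|^2$ at $\tau=0$, $z=0$. Put $u_k=\partial_{z_k}\varrho(\cdot,\cdot;0,0)$.

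**Lemma 4.3.**

1. *For $t$ near $0$ and $z$ supported on a fixed finite set of modes, $\varrho$ is real analytic in $(t,x,a,\tau,z)$.*
2. *$u_k(0,0)\ne0$ for every $k\ge2$.*
3. *There are constants $\kappa_k$ of modulus one such that, uniformly for $|t|\le T$,*
$$u_k=\sqrt2\,\kappa_k\,\bar Q\,e^{i(4a^2-k^2)t}\cos kx+o(1)\qquad(k\to\infty).$$

**Proof:** (1) By (4.1),
$$\varrho(t,x;\tau,z)=\varrho(0,x;\tau+\tilde\mu t,R_{-\tilde\omega t}z).\tag{4.2}$$
A translation in $x$ can be moved through $F_0^T$ and $\Psi$ onto the trigonometric polynomial $w$, on which it acts analytically. Both $F_0^T$ and $\Psi$ are real analytic in $H^1$. This proves (1).

(2) At $\lambda=\sqrt{k^2/4-a^2}$, let $\psi$ be the solution of (3.1) at $q_c$ proportional to $e^{ikx/2}$. Neither of its components vanishes. Let $\varphi=(\lambda-i\mu\Sigma/2)\psi$. A direct calculation from (3.1) shows that $(\varphi_1^2,-\varphi_2^2)$ solves the complexified linearized NLS at $Q$. The corresponding variation of $|q|^2$ is
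$$\bar Q\varphi_1^2-Q\varphi_2^2=-\partial_x(\varphi_1\varphi_2),$$
which has mean zero. At $(0,0)$ we have $\Sigma_{11}=0$ and $\Sigma_{12}=1$. So the variation there equals
$$(a+\mu)(\lambda^2+\mu^2/4)(\psi_1^2-\psi_2^2).$$
This is nonzero, because $a(\psi_1^2-\psi_2^2)=-ik\psi_1\psi_2$ at $t=0$.

Take the even part of this linearized solution, which has the same value at $x=0$. As $t\to-\infty$ it is bounded, and its modes other than $\cos kx$ tend to zero. By the linearization of (4.1), its $\eta$-component vanishes, and so do its components along the modes $l\ge2$, $l\ne k$. The variation of $|q|^2$ is therefore a linear combination of $u_k$, $\bar u_k$ and $\partial_t|Q|^2$. The last function vanishes at $(0,0)$, so $u_k(0,0)\neq0$.

(3) By (4.1), replacing $T$ by a larger $T'$, and $\delta$ by the corresponding $\delta'$, only multiplies $u_k$ by a constant of modulus one. Let $f$ be the variation of $q$ produced by a unit variation $\zeta$ of $z_k$ at time $-T'$. By Lemma 4.2,
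$$f(-T')=\sqrt2\,e^{i\gamma}\zeta\cos kx+O(\delta'+k^{-2})\quad\text{in }|\cdot|_W ,$$
where $\gamma$ is independent of $k$ and $\zeta$. Also $f(-T')\to0$ weakly in $L^2$ as $k\to\infty$. The equation for $f$ is
$$if_t+f_{xx}+4a^2f=-Vf-2Q^2\bar f,\qquad V=4|Q|^2-4a^2,\qquad\langle V\rangle=0 .$$

Insert into the right side the free solution with datum $e^{inx}$. The Fourier coefficients of the Duhamel integral are time integrals of two kinds: of $\hat V_l(t)$ with phase $((n+l)^2-n^2)t$, $l\ne0$, and of $\widehat{Q^2}_l(t)$ with phase $((l-n)^2+n^2)t$. Both also carry smooth factors independent of $n$. By the Riemann–Lebesgue lemma and dominated convergence in $l$, the Duhamel integral tends to zero in $|\cdot|_W$ as $|n|\to\infty$. Superposition and Gronwall's inequality give, for fixed $T'$,
$$f(t)=e^{i(t+T')(\partial_x^2+4a^2)}f(-T')+o(1)\quad\text{in }|\cdot|_W .$$
The free flow is an isometry, and the variation of $|q|^2$ is $2\operatorname{Re}(\bar Qf)$. We obtain (3) with the error $O(\delta')+o(1)$, where the constant in $O(\delta')$ does not depend on $T'$. Since $\delta'$ is arbitrarily small, (3) follows. $\Box$

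## 5. Existence of Transversal Homoclinic Tubes

### 5.1 The Melnikov Potential

Define the regular function
$$L(\tau,z)=\int_{-T}^T\langle G(\varrho(t,\cdot\,;\tau,z))\rangle\,dt .$$
Let $\mathbf e_k$ be the unit vectors and $\mathbf d_m=\mathbf e_m-2\mathbf e_{m-1}+\mathbf e_{m-2}$. For a finitely supported integer vector $\ell=\sum\ell_k\mathbf e_k$, put
$$z^\ell=\prod_{\ell_k>0}z_k^{\ell_k}\prod_{\ell_k<0}\bar z_k^{|\ell_k|},\qquad \partial^\ell=\prod_{\ell_k>0}\partial_{z_k}^{\ell_k}\prod_{\ell_k<0}\partial_{\bar z_k}^{|\ell_k|}.$$
The integrand of $L$ vanishes near $t=\pm T$. So (4.1) gives $L(\tau,z)=L(0,R_{\tilde\omega\tau/\tilde\mu}z)$ for small $\tau$. The frequencies depend only on the actions, and no action divides $z^\ell$. Hence
$$\partial^\ell L(\tau,0)=e^{i(\ell\cdot\omega)\tau/\mu}\,\partial^\ell L(0,0).\tag{5.1}$$
Put $b_k=\partial_{z_k}L(0,0)$ and $c_m=\partial^{\mathbf d_m}L(0,0)$.

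**Lemma 5.1.** *Let $g\in\mathcal G_\omega$. There is $a>a_0$, with $a^2$ transcendental, such that $b_k\ne0$ for all $k\ge2$ and $\liminf_m|c_m|>0$. Moreover, $L$ and all $\partial_{z_k}L$, evaluated at $(\tau,z_2\mathbf e_2)$, are real analytic on a common neighborhood of $(\tau,z_2)=(0,0)$.*

**Proof:** Let $a>a_0$ be close to $a_0$, and let $z=z_2\mathbf e_2$, with $(\tau,z_2)$ small. Then $\varrho$ has a unique nondegenerate maximum. Its value $P$ lies in the interval where $g$ is analytic, and $\{\varrho\ge\rho_-\}$ lies in an analytic Morse chart. Let $\chi$ be analytic, and let $f$ be continuous and zero below $\rho_-$. Polar coordinates in the chart give
$$\iint f(\varrho)\,\chi\,dx\,dt=\int_{\rho_-}^Pf(s)\,m_\chi(s)\,ds .\tag{5.2}$$
The kernel $m_\chi$ is analytic in $s$ and the parameters, up to $s=P$. Its value $m_\chi(P)$ is a positive multiple of the value of $\chi$ at the maximum. If $f$ is analytic near $P$, then splitting the integral just below $P$ shows that it is analytic in the parameters. Taking $(f,\chi)=(G,1)$ and $(g,\partial_{z_k}\varrho)$ proves the last assertion.

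Now set $\tau=0$, $z=0$, and use $P$ as the parameter in place of $a$. Then $2\pi b_k=\int_{\rho_-}^Pg\,m_{u_k}\,ds$ is analytic for $P>\rho_-$ near $\rho_-$. Suppose that it vanishes identically. Differentiating in $P$ and using Lemma 4.3(2) gives $|g(P)|\le C_k\int_{\rho_-}^P|g|$. By Gronwall's inequality $g=0$ near $\rho_-$, a contradiction. So all $b_k$ are nonzero outside a countable set of $P$.

Put $\mathcal N(P)=\int_{\rho_-}^P|g''|$, which also bounds a constant multiple of the integrals of $|g|$ and $|g'|$. By Lemma 4.2, the $z$-derivatives of $\varrho$ are bounded uniformly in the mode numbers. The chain rule and (5.2) then give
$$2\pi c_m=\iint g'''(|Q|^2)\,u_m\bar u_{m-1}^2u_{m-2}\,dx\,dt+O(\mathcal N(P)).$$
By Lemma 4.3(3), up to a constant of modulus one,
$$u_m\bar u_{m-1}^2u_{m-2}=4|Q|^4e^{-2it}\cos mx\,\cos^2((m-1)x)\,\cos((m-2)x)+o(1).$$
The right side converges weakly to $\chi=|Q|^4e^{-2it}(\tfrac12+\cos2x)$, and $\chi(0,0)\ne0$. Apply (5.2) and integrate by parts once. We get
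$$\liminf_m|c_m|\ge c\,|g''(P)|-C\mathcal N(P),$$
with $c,C>0$ independent of $P$. By Gronwall's inequality, the right side cannot be nonpositive for all $P$ near $\rho_-$. It is therefore positive on an open interval. Choose $P$ there, avoiding countably many values. $\Box$

Suppose that $\tau_*$ is a nondegenerate critical point of $L(\cdot,z_*)$. We continue it to a function $\tau(z)$ and put $L^*(z)=L(\tau(z),z)$. Given $N\ge4$, define
$$\ell^m=\mathbf e_m\quad(3\le m\le N),\qquad \ell^m=\mathbf d_m\quad(m>N).$$

**Condition (M).** The number $a^2$ is transcendental. There are a small $z_*\neq0$ supported on the mode $2$, a small nondegenerate critical point $\tau_*$ of $L(\cdot,z_*)$, and $N\ge4$, such that
$$\inf_{m\ge3}|\partial^{\ell^m}L^*(z_*)|>0 .$$

Let $\mathcal G_*$ be the set of $g$ for which (M) holds for some $a$. The function $L$ is linear in $g$. Its derivatives of any fixed order are bounded, uniformly in the mode numbers, by a $C^l$ norm of $g$. Hence $\mathcal G_*$ is open.

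**Lemma 5.2.** *$\mathcal G_\omega\subset\mathcal G_*$.*

**Proof:** Take $a$ from Lemma 5.1 and $z_*=\zeta(\bar b_2/|b_2|)\mathbf e_2$, with $\zeta>0$ small. By (5.1),
$$L(\tau,z_*)=L(0,0)+2\zeta|b_2|\cos(\omega_2\tau/\mu)+O(\zeta^2).$$
The implicit function theorem for $\zeta^{-1}\partial_\tau L$ gives a critical point $\tau_*=O(\zeta)$, analytic in $\zeta$, with $|\partial_\tau^2L|\ge c\zeta$.

For $k\ge3$, the function $\partial_{z_k}L^*(z_*)=\partial_{z_k}L(\tau_*,z_*)$ is analytic in $\zeta$ on an interval independent of $k$. It equals $b_k\ne0$ at $\zeta=0$. So all these numbers are nonzero outside a countable set of $\zeta$.

Call $\ell$ a *proper part* of $\mathbf d_m$ if $z^\ell$ divides $z^{\mathbf d_m}$ and $\ell\ne0,\mathbf d_m$. Since $\omega_k=k^2+O(1)$, every proper part satisfies $|\ell\cdot\omega|\ge m$ for large $m$. The derivatives $\partial_\tau^{j+1}\partial^\ell L$ are uniformly bounded, so (5.1) gives $\partial_\tau^j\partial^\ell L(0,0)=O(1/m)$. Also $L(\tau,0)$ is constant. By regularity, for $m\ge1/\zeta$,
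$$\partial_\tau^j\partial^\ell L(\tau_*,z_*)=O(\zeta)\qquad(1\le j\le5,\ \ \ell=0\text{ or a proper part}),\tag{5.3}$$
with constants independent of $m$ and $\zeta$.

Differentiate $\partial_\tau L(\tau(z),z)=0$. Using (5.3), the bound $|\partial_\tau^2L|\ge c\zeta$ and induction, we get $\partial^\ell\tau(z_*)=O(1)$ for all proper parts $\ell$.

Now expand $\partial^{\mathbf d_m}L^*$ by the chain rule. One term is $\partial^{\mathbf d_m}L$. The term $\partial_\tau L\cdot\partial^{\mathbf d_m}\tau$ vanishes. Every other term is a quantity from (5.3) times bounded factors. Thus
$$\partial^{\mathbf d_m}L^*(z_*)=c_m+O(\zeta)\qquad(m\ge1/\zeta).$$
Choose $\zeta$ small and outside the countable set, and then choose $N$ large. $\Box$

### 5.2 The Tube and Its Scattering Map

Fix $g\in\mathcal G_*$ and write $F=F_\varepsilon^{2T}$. We write $z\to z'$ if:

- $F$ maps a point $p=(\xi,0,z)\in\mathcal B$ with $\xi>0$ to a point $p'=(0,\eta,z')\in\mathcal B$ with $\eta>0$;
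- $\partial_\xi(\xi\circ F)(p)\neq0$.

Since $F$ is symplectic,
$$\partial_\xi(\xi\circ F)(p)=\partial_\eta(\eta\circ F^{-1})(p').\tag{5.4}$$
Complex conjugation reverses the flow. Hence
$$z\to z'\quad\text{implies}\quad\bar z'\to\bar z .\tag{5.5}$$

**Theorem 5.3.** *There are $\varepsilon_0>0$ and an $H^1$-ball $\mathcal V$ about $z_*$ such that, for $0<|\varepsilon|<\varepsilon_0$, the manifolds $W^{cu}$ and $W^{cs}$ meet transversally along a homoclinic tube over $\mathcal V$. The tube defines a map $S$ with $z\to S(z)$. On each $\mathcal V\cap H^\sigma$, the map $S$ is a symplectic local diffeomorphism that preserves $h$. For every $m\ge3$, the function*
$$\Lambda_m(z)=\int e^{-i\ell^m\cdot\theta}\,I_m(S(R_\theta z))\,d\theta$$
*is nonzero on $\mathcal V$ wherever $z^{\ell^m}\ne0$. Here $\theta$ ranges over the torus $\{\theta_2=0\}$ with its Haar measure.*

**Proof:** We have $F_0^{-2T}F=\mathrm{id}+\varepsilon X+O(\varepsilon^2)$, where $X$ is the Hamiltonian field of $\int_0^{2T}H_1\circ F_0^t\,dt$. On $\{\eta=0\}$ this integral equals $L$. Since $F_0^{2T}$ preserves $\xi\eta$ and $I_m$, at $p=(\delta e^\tau,0,z)$ we get
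$$(\xi\eta)(Fp)=\varepsilon\,\partial_\tau L+O(\varepsilon^2),\qquad I_m(Fp)=I_m+\varepsilon\,\partial_{\theta_m}L+O(\varepsilon^2).\tag{5.6}$$
After division by $\varepsilon$, both increments are regular functions of $(\varepsilon,\tau,z)$, uniformly in $m$.

By (M), the equation $\varepsilon^{-1}(\xi\eta)(Fp)=0$ has a regular solution $\tau_\varepsilon(z)$ for $(\varepsilon,z)$ near $(0,z_*)$, with $\tau_0(z)=\tau(z)$. As $\eta(Fp)$ is close to $\delta$, this is a simple zero of $\xi(Fp)$ when $\varepsilon\ne0$. These points form the tube. Let $S(z)$ be the $z$-component of $Fp$.

The tube is a graph over $z$ in $\{\eta=0\}$. By (5.4), its image is locally a graph over $z$ in $\{\xi=0\}$. So $S$ is a local diffeomorphism in every $H^\sigma$. On both hyperplanes the symplectic form reduces to its $z$-part and $H$ reduces to $h$. Hence $S$ is symplectic and preserves $h$.

Put $f_m=\varepsilon^{-1}(I_m\circ S-I_m)$. By (5.6), $f_m=\partial_{\theta_m}L^*$ at $\varepsilon=0$. The $m$-th entry of $\ell^m$ is $1$, and the $m$-th coordinate of $z_*$ is $0$. Regularity therefore gives, uniformly in $m$,
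$$\partial^{\ell^m}f_m(z)=i\,\partial^{\ell^m}L^*(z_*)+O(|\varepsilon|+\|z-z_*\|_1).$$
By (M), we can shrink $\mathcal V$ and $\varepsilon_0$ so that the error is less than half the modulus of the main term, for all $m$.

For a smooth function $f$ of one complex variable, let $f_{[j]}(s)$ be its $j$-th Fourier coefficient on the circle of radius $s$. For $j\ge1$,
$$f_{[j]}(s)=2s^{-j}\int_0^st^j\,(\partial_zf)_{[j-1]}(t)\,dt ,$$
and the conjugate formula holds for negative indices. Apply this repeatedly in the variables that occur in $z^{\ell^m}$. It shows that $\Lambda_m(z)$ is a positive constant times $\varepsilon z^{\ell^m}$ times an average, with positive weights, of $\partial^{\ell^m}f_m$. The average is over points $z'$ with $z'_2=z_2$ and $|z_k'|\le|z_k|$. These points lie in $\mathcal V$, so the average is nonzero. $\Box$

We can now define $\mathcal D$. We have $\partial h/\partial I_2=\tilde\omega_2\ge c>0$ and $h(z)=h(z_2\mathbf e_2)+O(\sum_{k\ge3}k^2I_k)$. Choose a small $r$ and a small interval $\mathcal E$ about $h(z_*)$. For each $E\in\mathcal E$ and each $I=(I_k)_{k\ge3}$ with $\sum k^2I_k<r^2$, there is then exactly one torus $\mathbb T(E,I)\subset W^c$ with these data. It depends continuously on them. Its points with $\arg z_2=\arg z_{*2}$ lie in $\mathcal V$. The union of these tori is $\mathcal D$.

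## 6. Diffusion Among the Tori of the Center Manifold

Fix $0<|\varepsilon|<\varepsilon_0$ and $\sigma$. In Sections 6.1 and 6.2, topological notions refer to $H^\sigma$. Let $\mathcal U\subset\mathcal S^\sigma$ be open and forward invariant. Put
$$K_0=\{z\in W^c\cap H^\sigma:\ (0,\eta,z)\in\mathcal U\text{ for some }0<\eta<2\delta\}.$$
This set is open. Let $K$ be its closure in $W^c\cap H^\sigma$.

### 6.1 An Inclination Lemma

**Lemma 6.1.** *The set $K$ is invariant under all $R_\theta$. For $z\in\mathcal V\cap H^\sigma$, we have $z\in K$ if and only if $S(z)\in K$.*

**Proof:** The functions $k\sqrt{k^2-y}$ of $y$ have distinct branch points, so they are linearly independent. Since $a^2$ is transcendental, the $\omega_k$ are rationally independent. Thus, for each finitely supported integer vector $\ell\ne0$, the analytic function $\ell\cdot\tilde\omega$ on $W^c$ has a nowhere dense zero set.

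By Baire's theorem, nonresonant points are dense in $K_0$. By (4.1), $K_0$ contains their forward orbits. By Kronecker's theorem, $K$ contains their tori. This proves the first assertion.

Next let $z\in K$ and $z\to z'$, through the points $p=(\xi_0,0,z)$ and $p'$. Take a short segment
$$\Gamma=\{(\xi,0,z):|\xi-\xi_0|\le\kappa\}.$$
Its image under $F$ is close to $p'$, and $\xi\circ F$ has opposite signs at its ends.

Choose $y\in K_0$ near $z$, with $(0,\eta_0,y)\in\mathcal U$. Let $\tilde\mu,\tilde\omega$ be evaluated at $(0,0,y)$. For large $t$, the points $(\xi e^{-\tilde\mu t},\eta_0,y)$, $|\xi-\xi_0|\le\kappa$, lie in $\mathcal U$. Each of their rates in (4.1) differs from the rate at $(0,0,y)$ by $O(e^{-\tilde\mu t})$. By dominated convergence in $k$, their images at time $t$ are
$$(\xi,0,R_{-\tilde\omega t}y)+o(1),$$
uniformly in $\xi$. Let $t\to\infty$ along a sequence for which $R_{-\tilde\omega t}y\to y$.

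We find arcs in $\mathcal U$ that are uniformly as close to $\Gamma$ as we wish. Their images under $F$ lie in $\mathcal U$ and cross $\{\xi=0\}$ near $p'$. Since $\kappa$ is arbitrary, $z'\in K$.

The converse follows from (5.5), because a point and its complex conjugate lie on the same torus. $\Box$

### 6.2 Moving the Actions

**Proposition 6.2.** *If $K$ contains a neighborhood of a point of $\mathcal D$ of energy $E$, then it contains all points of $\mathcal D\cap H^\sigma$ of energy $E$.*

**Proof:** We use the following theorem of Brezis [4]. Let $X$ be a locally Lipschitz vector field on an open subset of a Banach space, and let $K$ be relatively closed. If
$$\operatorname{dist}(z+tX(z),K)=o(t)\quad\text{as }t\downarrow0,\text{ for all }z\in K,\tag{6.1}$$
then forward integral curves starting in $K$ remain in $K$.

Fix $m\ge3$. Let $Y$ be the pullback by $S$ of the Hamiltonian field of $I_m$. It is smooth on $\mathcal V\cap H^\sigma$, and it is the Hamiltonian field of $I_m\circ S$. Its flow preserves $h$. By Lemma 6.1 it preserves $K$ in both time directions. The same holds for $Y_\theta=R_\theta^{-1}Y\circ R_\theta$ whenever $\theta_2=0$.

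Composing flows shows that every finite real linear combination of the $Y_\theta$ satisfies (6.1). Condition (6.1) also survives pointwise limits of vector fields. It therefore holds for $X$ and $-X$, where
$$X=\int\cos(\ell^m\cdot\theta)\,Y_\theta\,d\theta .$$
The field $X$ is locally Lipschitz, because $Y$ is smooth and each torus is compact in $H^\sigma$. So its flow preserves $K$, and it also preserves $h$.

The field $X$ is the Hamiltonian field of $\operatorname{Re}\Lambda_m$, and $\Lambda_m(R_\theta z)=e^{i\ell^m\cdot\theta}\Lambda_m(z)$. Along its flow, exactly,
$$\dot I_k=-(\ell^m)_k\operatorname{Im}\Lambda_m(z)\qquad(k\ge3).\tag{6.2}$$

Let $\mathcal P_M$ be the set of $I$ with $I_3,\dots,I_M>0$, with $I_k=0$ for $k>M$, and with $\sum k^2I_k<r^2$. It is a convex open subset of $\mathbb R^{M-2}$. The set
$$\mathcal C_M=\{I\in\mathcal P_M:\ \mathbb T(E,I)\subset K\}$$
is closed in $\mathcal P_M$.

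Let $I\in\mathcal C_M$ and $3\le m\le M$. By Theorem 5.3, after rotating $z_m$ if necessary, there is $z\in\mathbb T(E,I)\cap\mathcal V$ with $\operatorname{Im}\Lambda_m(z)\ne0$. By (6.2) and Lemma 6.1, $\mathcal C_M$ contains an open segment about $I$ in the direction $\ell^m$. Being closed, it contains the whole chord of $\mathcal P_M$ in that direction.

The vectors $\ell^3,\dots,\ell^M$ form a basis of $\mathbb R^{M-2}$. So any two points of $\mathcal P_M$ are joined by a polygon made of pieces of such chords. Hence $\mathcal C_M$ is empty or equals $\mathcal P_M$. By hypothesis it is nonempty for all large $M$. The corresponding tori are dense among the points of $\mathcal D\cap H^\sigma$ of energy $E$, and $K$ is closed. $\Box$

### 6.3 Proof of the Main Results

**Proof of Theorem 2.1:** The set $\mathcal G_*$ is open, and it is dense by Lemma 5.2. Call a smooth datum *captured* if its forward orbit contains a point $(0,\eta,y)$ with $0<\eta<2\delta$ and $y\in\mathcal D$. We first prove the following claim.

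> Let $O\subset\mathcal S^\sigma$ be open and contain a captured datum of energy $E$. Let $O'\subset\mathcal S^\sigma$ be a neighborhood of a point $z'\in\mathcal D\cap H^\sigma$ of energy $E$. Then $O$ contains a captured datum whose orbit visits $O'$ at arbitrarily large times.

Apply Proposition 6.2 to $\mathcal U=\bigcup_{t\ge0}F_\varepsilon^t(O)$. It gives $z'\in K$. Since $K_0$ is open, it contains a finitely supported $y\in\mathcal D$ with $(0,0,y)\in O'$. So some point $(0,\eta,y)$ lies on a forward orbit from $O$. That orbit is smooth, and by (4.1) it accumulates at $(0,0,y)$. This proves the claim.

Every neighborhood of a smooth point $z\in\mathcal D$ contains captured data $(0,\eta,z)$ of the same energy. Every $\mathcal S^\infty$-neighborhood contains the smooth points of some $\mathcal S^\sigma$-neighborhood. Part 1 follows.

For part 2, choose a sequence of finitely supported values of $(\arg z_2,z_3,z_4,\dots)$ with $\sum_{k\ge3}k^2|z_k|^2<r^2$. We require it to be dense in every $H^\sigma$, with each value repeated infinitely often. Let $z^j(E)\in\mathcal D$ be the point with the $j$-th value and energy $E$. It depends continuously on $E$.

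Start with an open ball $O_0\subset\mathcal S^{\sigma_0}$ about the given point, whose smooth points lie in the given neighborhood. We construct open balls $O_j\subset\mathcal S^{\sigma_0+j}$ and times $t_j>j$ with these properties:

- $O_j$ has radius at most $2^{-j}$ and is centered at a captured datum;
- $\overline{O_j}\subset O_{j-1}$;
- every $q\in O_j$ satisfies $H(q)\in\mathcal E$ and
$$\operatorname{dist}_{H^{\sigma_0+j}}\big(F_\varepsilon^{t_j}q,\ z^j(H(q))\big)<1/j .\tag{6.3}$$

To obtain $O_j$, take a captured datum in $O_{j-1}$, of energy $E$. Take a small $H^{\sigma_0+j}$-neighborhood of it in $O_{j-1}$, on which $z^j(H(q))$ stays close to $z^j(E)$. Apply the claim with $z'=z^j(E)$, and take a small ball about the resulting datum.

The centers converge in every $H^\sigma$ to a smooth datum that lies in all $O_j$. Let $E$ be its energy. By (6.3), its $\omega$-limit set in $\mathcal S^\infty$ contains every $z^j(E)$. These points are dense among the smooth points of $\mathcal D$ of energy $E$. $\Box$

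**Proof of Corollary 2.2:** The $\omega$-limit set in $\mathcal S^\infty$ is nonempty, so the lower limits are finite. For each $m\ge3$ it contains a point of $\mathcal D$ with $m|z_m|=r/2$. These points have no subsequence converging in $H^1$. The forward orbit is therefore not precompact in $H^1$, and so it is unbounded in $H^s$ for every $s>1$. $\Box$

## 7. Conclusion

The transversal homoclinic tube of the perturbed NLS equation carries Arnold diffusion in all actions, over a region that does not shrink as $\varepsilon\to0$. In particular, an amount of energy independent of $\varepsilon$ can be sent to arbitrarily high modes and brought back, infinitely often, along one smooth solution.

The proof gives no estimate of the diffusion time, and the accumulation is proved on a piece of the center manifold rather than on an open part of the full energy surface. It also uses the vanishing of $g$ near the plane wave, so it does not cover globally analytic perturbations. For those, the tori of $W^c$ are no longer automatically invariant, and Lemma 6.1 would need a substitute.
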